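\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ii}{\mathrm{i}}
\numberwithin{equation}{section}

\begin{document}
\title[Planar functions in characteristic two are quadratic]{Every abelian $(2^n,2^n,2^n,1)$-relative difference set comes from a commutative semifield}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every planar function on $\F_{2^n}$ is the sum of a Dembowski-Ostrom polynomial and an affine function. Equivalently, every shift plane of even order is a commutative semifield plane. This solves a problem posed by Zhou in 2012. We also extend Zhou's theorem on two-valued planar functions: a planar function with values in a subspace of dimension at most $n/121$ is affine. Finally, for $n\ge6$ the largest output dimension of a non-quadratic shifted-bent mapping in $n$ variables lies between $n-3$ and $n-1$, and it equals $n-1$ when $n\equiv3\pmod 4$.
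\end{abstract}
\maketitle

\section{Introduction}

Let $N$ be a subgroup of a finite group $G$. A subset $D$ of $G$ is a \emph{relative difference set} (RDS) with parameters $([G:N],\#N,\#D,\lambda)$ if each element outside $N$ is the difference of exactly $\lambda$ ordered pairs from $D$, and no nonzero element of $N$ is such a difference. Ganley and Spence \cite{GS} showed that a $(q,q,q,1)$-RDS with $N$ normal defines a projective plane $\Pi$ of order $q$. Its affine points are the elements of $G$, and its affine lines are the translates of $D$ and the cosets of $N$. For abelian $G$, one calls $\Pi$ a \emph{shift plane} and $G$ a \emph{shift group}.

A finite \emph{presemifield} is a finite abelian group with a biadditive multiplication without zero divisors. Each commutative presemifield defines a shift plane, called a \emph{commutative semifield plane}. For odd $q$ there are other shift planes, found by Coulter and Matthews \cite{CM}. For even $q$ and abelian $G$, Ganley \cite{Ganley} proved that $q=2^n$, $G\cong\Z_4^n$ and $N=2G$. Zhou \cite{Zhou} described the RDSs in this group by \emph{planar} (also \emph{pseudo-planar} or \emph{modified planar}) functions. These are the functions $f:\F_{2^n}\to\F_{2^n}$ for which
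$$x\mapsto f(x+a)+f(x)+ax$$
is bijective whenever $a\ne0$. By \cite[Theorem 3.1]{Zhou}, $\Pi$ is a commutative semifield plane exactly when $f$ is a Dembowski-Ostrom polynomial $\sum_{j<k}c_{jk}x^{2^j+2^k}$ up to affine terms. Problem 1 of \cite{Zhou} asks whether any other planar function exists, and \cite[Theorem 4.1]{Zhou} rules this out for functions with two values.

The planar functions constructed later, for instance in \cite{Hu,Qu,ScZi,SZ}, all have this form. Scherr and Zieve \cite{ScZi} checked by computer that no monomial is an exception for $n\le14$. M\"uller and Zieve \cite{MZ} showed that planar monomials of degree at most $2^{n/4}$ are affine, and Bartoli and Schmidt \cite{BS} extended this to polynomials. We solve the problem with no hypothesis on $f$.

\begin{theorem}\label{th_main}
Every planar function on $\F_{2^n}$ is the sum of a Dembowski-Ostrom polynomial and an affine function. Every shift plane of even order is a commutative semifield plane.
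\end{theorem}

The proof uses the divisibility of character sums. This is a classical source of degree bounds: see Rothaus \cite{Rothaus} for bent functions, \cite{CCZ} for almost bent functions, and Beierle and Beyne \cite{BB} for planar functions in odd characteristic. Those bounds grow linearly with $n$, whereas the characters of order $4$ of $\Z_4^n$ lead to the bound $2$. By a different argument with character sums modulo a prime ideal, Low and Schmidt \cite{LS} recently classified the planes of order $q$ with an abelian collineation group of order $q(q-1)$.

With Theorem \ref{th_main} we can strengthen \cite[Theorem 4.1]{Zhou}, which is the case $r=1$ of the next result.

\begin{theorem}\label{th_image}
Let $f$ be a planar function on $\F_{2^n}$ whose values lie in a coset of an $\F_2$-subspace of dimension $r\ge1$. If $r=1$ or $n\ge121r$, then $f$ is affine.
\end{theorem}

We have not optimized the constant, but the order of magnitude is best possible. Indeed, $cx^{2^r+1}$ is planar on $\F_{2^{2r}}$ for each $c\in\F_{2^r}^*$ whose trace from $\F_{2^r}$ to $\F_2$ is $0$ \cite{SZ}, and its values lie in $\F_{2^r}$.

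For $1\le m\le n$, call $h=(h_0,\dots,h_{m-1}):\F_2^n\to\F_2^m$ \emph{shifted-bent} if
\begin{equation}\label{eq:sb}
x\mapsto\sum_{j\in\Omega}\bigl(h_j(x+a)+h_j(x)+x_ja_j\bigr)
\end{equation}
is balanced for all $a\neq0$ and all nonempty $\Omega\subseteq\{0,\dots,m-1\}$. The \emph{degree} of $h$ is the largest degree of the algebraic normal forms of the $h_j$. Problem 2 of \cite{Zhou} asks for the largest $m=m(n)$ for which a shifted-bent mapping of degree at least $3$ exists. The earlier non-quadratic constructions that we know of have $m\le n/2$; see \cite[Section 5]{Zhou}, and \cite{AKMPP,AM} for such mappings under the name \emph{vectorial bent$_4$ functions}.

\begin{theorem}\label{th_component}
\begin{enumerate}
\item A shifted-bent mapping $\F_2^n\to\F_2^m$ has degree at most $n-m+2$. For each positive value of $n-m$, equality occurs for infinitely many $n$.
\item For $n\ge6$ we have $n-3\le m(n)\le n-1$. If in addition $n\equiv3\pmod4$, then $m(n)=n-1$.
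\end{enumerate}
\end{theorem}

Section \ref{se_degree} proves the degree bound. Section \ref{se_plane} applies it to planes and to $\Z_4$-linear codes. Section \ref{se_image} contains the proof of Theorem \ref{th_image}, and Section \ref{se_component} the constructions for Theorem \ref{th_component}.

\section{Degree of the representations of $D$}\label{se_degree}

Let $1\le m\le n$, $G=\Z_4^m\times\Z_2^{n-m}$ and $N=2G$. We extend the notation of \cite{Zhou} to this group. For $x\in\F_2^n$ and $y\in\F_2^m$, with entries read as the integers $0$ and $1$, put
$$\lfloor x,y\rfloor=(x_0+2y_0,\dots,x_{m-1}+2y_{m-1},x_m,\dots,x_{n-1})\in G.$$
With $x\odot a=(x_0a_0,\dots,x_{m-1}a_{m-1})$, we have
\begin{equation}\label{eq:add}
\lfloor x,y\rfloor+\lfloor a,b\rfloor=\lfloor x+a,\,y+b+x\odot a\rfloor .
\end{equation}
Each transversal of $N$ has the form $D=\{\lfloor x,h(x)\rfloor:x\in\F_2^n\}$ for a unique $h:\F_2^n\to\F_2^m$, its \emph{$\F_2^n$-representation}. By \eqref{eq:add}, the number of ways to write $\lfloor a,b\rfloor$ as a difference from $D$ is the number of solutions $x$ of
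$$h(x+a)+h(x)+x\odot a=b.$$
A mapping to $\F_2^m$ takes all values equally often if and only if all its nonzero components are balanced. Hence $D$ is a $(2^n,2^m,2^n,2^{n-m})$-RDS relative to $N$ if and only if $h$ is shifted-bent. We assume this from now on.

The characters of $G$ take values in $\Z[\ii]$, where $\ii^2=-1$. Up to units, $\pi=1+\ii$ is the only prime of $\Z[\ii]$ dividing $2$. We have $\pi^2=2\ii$ and $\Z[\ii]/(\pi)=\F_2$. Write $\chi(S)=\sum_{g\in S}\chi(g)$ for $S\subseteq G$. The next lemma is standard; compare \cite[Section 2]{SZ}.

\begin{lemma}\label{le:char}
Modulo $\pi^{n+1}$, we have $\chi(D)\equiv0$ if the character $\chi$ is trivial on $N$, and $\chi(D)\equiv\pi^n$ otherwise.
\end{lemma}
\begin{proof}
In the first case $\chi(D)\in\{0,2^n\}$, because $D$ is a transversal, and $2^n$ is divisible by $\pi^{2n}$. In the second case
$$\chi(D)\overline{\chi(D)}=2^n+2^{n-m}\bigl(\chi(G)-\chi(N)\bigr)=2^n.$$
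So $\chi(D)$ is $\pi^n$ times a unit, and every unit is congruent to $1$ modulo $\pi$.
\end{proof}

Put $\omega_j=1$ for $0\le j<m$ and $\omega_j=2$ for $m\le j<n$. For $U\subseteq\{0,\dots,n-1\}$, write $\omega(U)=\sum_{j\in U}\omega_j$ and $x^U=\prod_{j\in U}x_j$.

\begin{theorem}\label{th_degree}
Let $h:\F_2^n\to\F_2^m$ be shifted-bent. If $x^V$ occurs in the algebraic normal form of some $h_k$, then $\omega(V)\le n-m+2$. In particular, $\deg h\le n-m+2$.
\end{theorem}
\begin{proof}
Define characters of $G$ by $\chi_j(g)=\ii^{g_j}$ for $j<m$ and $\chi_j(g)=(-1)^{g_j}$ for $j\ge m$. Fix $k<m$ and consider the function
$$\theta=(\chi_k-1)(\chi_k-\ii)=(\chi_k^2-1)-\pi(\chi_k-1)$$
on $G$. For any character $\chi$, the characters $\chi_k^2\chi$ and $\chi$ agree on $N$. By Lemma \ref{le:char},
\begin{equation}\label{eq:theta}
\sum_{g\in D}\theta(g)\chi(g)=(\chi_k^2\chi)(D)-\chi(D)-\pi\bigl((\chi_k\chi)(D)-\chi(D)\bigr)\equiv0\pmod{\pi^{n+1}}.
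\end{equation}

The values of $\chi_k-1$ and $\theta$ are as follows:
$$\begin{array}{c|cccc}
g_k&0&1&2&3\\\hline
\chi_k(g)-1&0&\ii\pi&\ii\pi^2&-\pi\\
\theta(g)&0&0&-\ii\pi^3&\pi^3
\end{array}$$
For $j\ge m$, the value $\chi_j(g)-1$ is $0$ if $g_j=0$ and $\ii\pi^2$ if $g_j=1$. Thus for $g=\lfloor x,h(x)\rfloor$ and every $j$, the following quotients lie in $\Z[\ii]$ and satisfy
\begin{equation}\label{eq:digits}
\frac{\chi_j(g)-1}{\pi^{\omega_j}}\equiv x_j,\qquad \frac{\theta(g)}{\pi^3}\equiv h_k(x)\pmod\pi .
\end{equation}

For a set $U$ of indices, let
$$S_U=\sum_{g\in D}\theta(g)\prod_{j\in U}(\chi_j(g)-1).$$
The product is an integral linear combination of characters, so $\pi^{n+1}$ divides $S_U$ by \eqref{eq:theta}. By \eqref{eq:digits}, the quotient $S_U/\pi^{\omega(U)+3}$ is a Gaussian integer congruent to $\sum_xh_k(x)x^U$ modulo $\pi$. Therefore, in $\F_2$,
\begin{equation}\label{eq:moment}
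\sum_{x\in\F_2^n}h_k(x)x^U=0\qquad\text{whenever }\omega(U)\le n-3.
\end{equation}

It suffices to treat a set $V$ that is maximal under inclusion among the monomials of $h_k$. Let $U$ be its complement. The sum $\sum_xx^{V'}x^U$ is $1$ if $V'\supseteq V$ and $0$ otherwise, so $\sum_xh_k(x)x^U=1$. By \eqref{eq:moment} we have $\omega(U)\ge n-2$, and hence
$$\omega(V)=2n-m-\omega(U)\le n-m+2.$$
\end{proof}

We can now prove the first assertion of Theorem \ref{th_main}.

\begin{corollary}\label{co_planar}
Every planar function $f$ on $\F_{2^n}$ is the sum of a Dembowski-Ostrom polynomial and an affine function.
\end{corollary}
\begin{proof}
We change representation as in \cite[Theorem 2.1]{Zhou}. Identify $\F_{2^n}$ with $\F_2^n$ through a basis $\xi_0,\dots,\xi_{n-1}$. Put $\mu(x)=\sum_{j<k}x_jx_k\xi_j\xi_k$ and define $h$ by $h(x)^2=f(x)+\mu(x)$. Since $\mu(x+a)+\mu(x)+\mu(a)=ax+(x\odot a)^2$, we have
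$$\bigl(h(x+a)+h(x)+x\odot a\bigr)^2=f(x+a)+f(x)+ax+\mu(a).$$
So $h$ is shifted-bent with $m=n$, and $\deg h\le2$ by Theorem \ref{th_degree}. Squaring is $\F_2$-linear, so $f$ also has degree at most $2$ in the coordinates $x_j$. Each $x_j$ is a linearized polynomial in $x$, and the claim follows.
\end{proof}

\section{Coordinatization of $\Pi$}\label{se_plane}

The following theorem completes the proof of Theorem \ref{th_main}.

\begin{theorem}\label{th_semifield}
Let $q$ be even, and let $D$ be a $(q,q,q,1)$-RDS in an abelian group $G$, translated so that $0\in D$. Then there are a commutative presemifield $(\F_2^n,+,*)$ and a labeling of $G$ by $\F_2^n\times\F_2^n$ such that
$$(x,y)+(a,b)=(x+a,\,y+b+x*a),\qquad D=\{(x,0):x\in\F_2^n\}.$$
The plane $\Pi$ is the plane over this presemifield.
\end{theorem}
\begin{proof}
By Ganley's theorem we may take $G=\Z_4^n$ and $N=2G$. The representation $h$ of $D$ satisfies $h(0)=0$, and $\deg h\le2$ by Theorem \ref{th_degree}. So the commutative product
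$$x*a=h(x+a)+h(x)+h(a)+x\odot a$$
is biadditive. It has no zero divisors, because $x\mapsto x*a$ is bijective for $a\neq0$. Give $\lfloor x,h(x)+y\rfloor$ the label $(x,y)$. Then \eqref{eq:add} becomes the stated addition rule. The translate $D+(a,b)$ is the line $y=a*x+(a*a+b)$, and the cosets of $N$ are the lines on which $x$ is constant.
\end{proof}

By the Dembowski-Piper classification \cite{DP}, an abelian collineation group of order $q^2$ of a plane of order $q$ is a shift group, a group of elations with a common axis, or a group of elations with a common center. This gives the following consequence.

\begin{corollary}
A projective plane of even order $q$ with an abelian collineation group of order $q^2$ is a translation plane or the dual of a translation plane.
\end{corollary}

\begin{remark}
The Coulter-Matthews planes show that Theorem \ref{th_semifield} needs $q$ to be even. If $G$ is not abelian, then $\Pi$ need not be a semifield plane either. Let $s=2^{2k+1}\ge8$ and $a^\sigma=a^{2^{k+1}}$. The L\"uneburg plane of order $s^2$ is a translation plane on $\F_s^4$ that is not a semifield plane \cite{Lu}. A Sylow $2$-subgroup of its Suzuki group consists of linear collineations $S(a,b)$, $a,b\in\F_s$, with
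$$S(a,b)S(a',b')=S(a+a',\,b+b'+a^\sigma a').$$
This subgroup fixes the component $V_\infty=\{x_3=x_4=0\}$, is regular on the other components, and acts on the last two coordinates by $(x_3,x_4)\mapsto(x_3+ax_4,x_4)$. Hence the collineations
$$v\mapsto vS(a,b)+(u_1,u_2,b,a^\sigma),\qquad a,b,u_1,u_2\in\F_s,$$
form a group. It is regular on the affine points and on the affine lines not parallel to $V_\infty$. So the plane comes from an $(s^2,s^2,s^2,1)$-RDS in this group, relative to the translations by $V_\infty$.
\end{remark}

Let $n\ge3$ be odd. Call a $\Z_4$-linear code of length $2^n$ \emph{Preparata-like} if it has $4^{2^n-n-1}$ words, only even Lee weights, and minimum Lee distance $6$. For each RDS $D$ as in Theorem \ref{th_semifield}, the code
$$C_D=\Bigl\{(c_g)\in\Z_4^D:\ \sum_{g\in D}c_g=0,\ \sum_{g\in D}c_gg=0\Bigr\}$$
is Preparata-like; see \cite[Section 2.2]{SZ} and the earlier construction from spreads in \cite{CCKS}. We obtain the converse.

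\begin{corollary}
Up to permuting and negating coordinates, every $\Z_4$-linear Preparata-like code $C$ equals $C_D$ for the RDS $D$ of a commutative presemifield.
\end{corollary}
\begin{proof}
Let $q=2^n$, and let $g_1,\dots,g_q$ be the images of the unit vectors in $\Gamma=\Z_4^q/C$. The minimum distance shows that $0,2g_1,\dots,2g_q$ are distinct. As $\#\Gamma=4^{n+1}$, this forces $\Gamma\cong\Z_4^{n+1}$. The coordinate sum modulo $2$ vanishes on $C$, and the induced map on $\Gamma$ lifts to a homomorphism $\varepsilon:\Gamma\to\Z_4$. After negating some coordinates, $\varepsilon(g_j)=1$ for all $j$. The elements $g_j-g_1$ then form a transversal $D$ of $2G$ in $G=\ker\varepsilon\cong\Z_4^n$, and $C=C_D$. A repeated nonzero difference in $D$ would give a nonzero codeword of Lee weight at most $4$. So $D$ is a $(q,q,q,1)$-RDS, and Theorem \ref{th_semifield} applies.
\end{proof}

\section{Nonexistence of planar functions with values in a small subspace}\label{se_image}

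In this section $F=\F_{2^n}$, $\Tr$ is the absolute trace, and orthogonality and adjoints refer to the form $\Tr(xy)$. The adjoint of $x\mapsto cx^{2^k}$ is $t\mapsto(ct)^{2^{-k}}$. Call $A(x)=\sum_{k=0}^{n-1}\alpha_kx^{2^k}$ \emph{alternating} if $\Tr(xA(x))=0$ for all $x\in F$. Such a map is self-adjoint, so $\alpha_k=0$ if and only if $\alpha_{-k}=0$, with subscripts read modulo $n$. No nonzero map $x\mapsto\alpha_0x$ is alternating. Hence a nonzero alternating $A$ satisfies
\begin{equation}\label{eq:high}
\alpha_k\ne0\quad\text{for some $k$ with }n/2\le k<n.
\end{equation}

\begin{proposition}\label{pr_directions}
Let $A\ne0$ be alternating, let $W\subseteq F$ be a subspace of dimension $r\ge1$, and let $\lambda_0\in F$. If $r=1$ or $n\ge121r$, then $A(x)/x\in\lambda_0+W^\perp$ for some $x\in F^*$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th_image}, assuming Proposition \ref{pr_directions}]
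We may assume that $f(0)=0$, so that the values of $f$ lie in a subspace $W$ of dimension $r$. By Corollary \ref{co_planar}, $B(x,y)=f(x+y)+f(x)+f(y)$ is biadditive. Suppose that $B\neq0$, and choose $\lambda_0$ such that $\Tr(\lambda_0B)$ is not identically zero. Then $\lambda_0\notin W^\perp$, and $\Tr(\lambda_0B(x,y))=\Tr(A(x)y)$ for a nonzero alternating $A$. Take $x\ne0$ with $\lambda=A(x)/x\in\lambda_0+W^\perp$. Then $\lambda\neq0$, and for all $y$,
$$\Tr\bigl(\lambda(B(x,y)+xy)\bigr)=\Tr(A(x)y+\lambda xy)=0.$$
So $y\mapsto B(x,y)+xy$ is not surjective, and $f$ is not planar.
\end{proof}

To prove the proposition we compare coefficients and apply Weil's bound. Hou, \"Ozbudak and Zhou \cite{HOZ} used these tools for the single condition that a trace of $A(x)/x$ never vanishes.

Suppose for the rest of this section that there is no $x$ as in the proposition. Let $w_1,\dots,w_r$ be a basis of $W$. For integers $a,b$ put $A_{b,a}=\alpha_{a-b}^{2^b}$, so that $A(x)^{2^b}=\sum_{a=0}^{n-1}A_{b,a}x^{2^a}$. Our assumption says that
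\begin{equation}\label{eq:product}
\prod_{j=1}^r\Bigl(1+\Tr(w_j\lambda_0)+\sum_{a,b=0}^{n-1}w_j^{2^b}A_{b,a}x^{2^a-2^b}\Bigr)=0\qquad\text{for all }x\in F^*.
\end{equation}
So all coefficients of the product vanish once the exponents are reduced modulo $2^n-1$.

The residues $2^a-2^b$ with $0\le a,b<n$ and $a\ne b$ are nonzero and pairwise distinct, as one sees from the binary expansions in $2^a+2^{b'}\equiv2^{a'}+2^b$. For $r=1$ this contradicts \eqref{eq:high}. In particular, Zhou's theorem now has a proof without computer calculations.

Now let $n\ge121r$ and put $\ell=16r$. By Moore's determinant, the vectors $v_b=(w_1^{2^b},\dots,w_r^{2^b})$ span $F^r$. The first term of $v_b,v_{b+4},v_{b+8},\dots$ that depends on its predecessors has at most $r$ predecessors, and their span is invariant under the coordinatewise map $z\mapsto z^{16}$. So any $r$ consecutive terms of this sequence span all $v_{b'}$ with $b'\equiv b\pmod4$. It follows that the vectors $v_{c(4r+1)+4j}$ with $0\le c<4$ and $0\le j<r$ span $F^r$. Choosing a basis among them, we get an $r$-set $T\subseteq[0,\ell-1]$, with mutual distances at least $4$, such that
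\begin{equation}\label{eq:moore}
\det(w_j^{2^b})_{1\le j\le r,\ b\in T}\ne0.
\end{equation}

Let $J$ be the interval of integers with $\min J=\ell+3$ and $n-7\le\max J\le n-4$ whose size is divisible by $4$. Then $\#J\ge n-\ell-9\ge6\ell$. Divide $J$ into \emph{blocks} of four consecutive integers.

\begin{lemma}\label{le:minor}
If $R\subseteq J$ has $r$ elements, at most one in each block, then $\det(A_{b,a})_{b\in T,\,a\in R}=0$.
\end{lemma}
\begin{proof}
Read positions modulo $n$. Let $e_i$ be $1$ on $R$, $-1$ on $T$, and $0$ elsewhere. We claim that a congruence
\begin{equation}\label{eq:exponent}
\sum_{j=1}^k(2^{a_j}-2^{b_j})\equiv\sum_{i=0}^{n-1}e_i2^i\pmod{2^n-1},\qquad k\le r,
\end{equation}
forces $k=r$, $\{a_j\}=R$ and $\{b_j\}=T$. Given the claim, the corresponding coefficient of \eqref{eq:product} is the product of the permanents of the matrix in \eqref{eq:moore} and the matrix in the lemma. Permanents are determinants in characteristic $2$, so the lemma follows.

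Merge equal terms and cancel opposite terms on the left of \eqref{eq:exponent} until it has the form $\sum d_i2^i$ with $d_i\in\{0,\pm1\}$. There are at most $r$ digits of each sign. Each step lowers the number of terms, so it is enough to show that $d=e$. We use cyclic carries, as in \cite{HX}. The numbers
$$c_{i-1}=\frac1{2^n-1}\sum_{j=0}^{n-1}(d_{i+j}-e_{i+j})2^j$$
are integers of absolute value less than $2$, and $d_i-e_i=2c_i-c_{i-1}$. This has three consequences, the third following from the first two:
\begin{enumerate}
\item[(a)] $c_{i-1}\ne0$ if and only if $d_i-e_i$ is odd;
\item[(b)] if $e_i=0$ and $c_i\ne0$, then $d_i\ne0$ and $c_{i-1}\neq0$;
\item[(c)] if $e_b\neq0$ and $e_{b-1}=e_{b-2}=d_b=0$, then $d_{b-1}$ and $d_{b-2}$ are nonzero.
\end{enumerate}

Group the elements of $R\cup T$ into clusters by joining those at distance at most $2$. Any three elements of $R$ span a distance of at least $5$. So a cluster is a singleton $\{b\}$, or a pair $\{b,b+1\}$ or $\{b,b+2\}$ in $R$. Assign the interval $[b-2,b]$ to a singleton and $[b-2,b+2]$ to a pair. These intervals are disjoint modulo $n$, and none contains a position $b+1$ with $b\in T$.

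Each interval contains at least as many nonzero digits of $d$ as its cluster has elements. By (c), this only needs checking for a pair $\{b,b'\}$ with $d_b\ne0$ and $d_{b'}=0$. In that case $c_{b-1}=0$ and $c_{b'-1}\ne0$ by (a). If $b'=b+2$, then $d_{b+1}\ne0$ by (b). If $b'=b+1$, then $d_b=1+2c_b$ gives $c_b=-1$, hence $c_{b+1}=-1$, and $d_{b+2}\ne0$ by (a).

Since $d$ has at most $2r$ nonzero digits, equality holds in every interval and $d$ vanishes outside the intervals. For $b\in T$ this gives $d_{b+1}=0$, and also $d_b\ne0$ by (c). So $c_{b-1}=c_b=0$ and $d_b=-1$. There is no room for further negative digits. Uniqueness of binary expansions now gives $d=e$.
\end{proof}

\begin{lemma}\label{le:param}
There are linearized polynomials $U\ne0$ and $V$ over $F$, of degree at most $2^{3\ell+8}$, such that $A(U(t))=V(t)$ for all $t\in F$.
\end{lemma}
\begin{proof}
For a linearized polynomial $P=\sum p_bz^{2^b}$ and $a\in\Z$, put $P[a]=\sum_bp_bA_{b,a}$. Then $P(A(x))=\sum_{a=0}^{n-1}P[a]x^{2^a}$, and for $Q=\sum q_jz^{2^j}$,
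\begin{equation}\label{eq:compose}
(Q\circ P)[a]=\sum_jq_jP[a-j]^{2^j}.
\end{equation}
For $P\ne0$, let $\nu(P)$ be the least $b$ with $p_b\neq0$.

Consider the columns of $(A_{b,a})_{b\in T,\,a\in J}$. By the defect form of Rado's theorem \cite[Section 11.2]{Oxley}, the largest number of independent columns with at most one in each block is
$$\min_X\bigl(\#X+\text{rank of the columns outside the blocks of }X\bigr),$$
where $X$ runs over the sets of blocks. By Lemma \ref{le:minor}, this number is less than $r$. So there are a set $X$ of blocks and an $F$-space $E$ of polynomials $P=\sum_{b\in T}p_bz^{2^b}$, with $\dim E>\#X$, such that $P[a]=0$ whenever $P\in E$ and $a\in J$ lies outside the blocks of $X$.

Choose six disjoint intervals of size $\ell$ in $J$, each a union of blocks. Let $[u,u+\ell-1]$ be one that contains the fewest blocks of $X$, say $y$ of them. Let $E'$ consist of those $P\in E$ with $P[a]=0$ throughout this interval. Then
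\begin{equation}\label{eq:dim}
\dim E'>\#X-4y\ge0.
\end{equation}
Fix a nonzero $P\in E'$. We show that $P[a]=0$ for $\min J+\ell\le a\le\max J-\ell$.

Suppose that this fails for some $a\ge u$, and let $a(P)$ be the least $a\ge u$ with $P[a]\ne0$. Let $P'\in E'$ be nonzero. There are nonzero linearized polynomials $Q,Q'$ of degree less than $2^\ell$ with $Q\circ P=Q'\circ P'$, because this is a system of $2\ell-1$ homogeneous linear equations in $2\ell$ unknowns. By \eqref{eq:compose}, the least $a\ge u+\ell$ with $(Q\circ P)[a]\ne0$ is $a(P)+\nu(Q)$. Hence $a(P')$ exists as well, and $a(P')+\nu(Q')=a(P)+\nu(Q)$. Since $\nu(Q)+\nu(P)=\nu(Q')+\nu(P')$, we get
$$a(P')=\nu(P')+a(P)-\nu(P).$$
As $P'$ varies, $\nu(P')$ takes $\dim E'$ different values in $T$. The resulting positions $a(P')$ lie in $J$ and have mutual distances at least $4$, so they lie in $\dim E'$ different blocks of $X$. They also lie in an interval of size $\ell$, so these blocks miss at least four of our six intervals. Therefore $\#X\ge\dim E'+4y$, contrary to \eqref{eq:dim}.

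If the claim fails for some $a<u$, we argue in the same way with the greatest $a<u+\ell$ such that $P[a]\ne0$, and with the greatest index of a nonzero coefficient in place of $\nu$. This proves the claim.

Consequently $P(A(x))=\sum_{a=-\ell-6}^{2\ell+2}P[a]x^{2^a}$ on $F$. Taking adjoints gives
$$A\Bigl(\sum_{b\in T}(p_bt)^{2^{-b}}\Bigr)=\sum_{a=-\ell-6}^{2\ell+2}(P[a]t)^{2^{-a}}.$$
Replacing $t$ by $t^{2^{2\ell+2}}$ yields $U$ and $V$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr_directions}]
Put $\delta=2^{3\ell+8}$, and note that $2^{r+1}\delta=2^{49r+9}\le2^{n/2}$. Take $U,V$ from Lemma \ref{le:param}. After replacing $t^2$ by $t$ as often as possible, one of them has a nonzero linear term. We claim that for some $x_0\in F$ the rational function
$$\rho(t)=\frac{V(t)+A(x_0)}{U(t)+x_0}$$
has a pole of odd order over the algebraic closure of $F$.

If $U$ has no linear term, take $x_0=0$ and the pole $t=0$. Otherwise each $U+x_0$ has only simple roots. If none of these roots is a pole, for any $x_0$, then $V$ vanishes at all roots of $U$. Division of linearized polynomials gives $V=M\circ U$ with $M$ linearized of degree at most $\delta<2^{n/2}$. Evaluating at a root of $U+x_0$ gives $A(x_0)=M(x_0)$ for every $x_0\in F$. This contradicts \eqref{eq:high} and proves the claim.

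We use Weil's bound in the following form \cite{MM}. If $\phi\in F(t)$ is a quotient of polynomials of degree at most $\delta$ and has a pole of odd order, then the sum of $(-1)^{\Tr(\phi(t))}$ over all $t\in F$ other than poles has absolute value at most $(2\delta-2)2^{n/2}+1$. Let $F'=\{t\in F:U(t)\ne x_0\}$, which omits at most $\delta$ elements. For $w\ne0$, the sum of $(-1)^{\Tr(w\rho(t))}$ over $F'$ therefore has absolute value at most $2\delta\,2^{n/2}$. Hence
$$\sum_{t\in F'}\sum_{w\in W}(-1)^{\Tr(w(\rho(t)+\lambda_0))}\ge2^n-\delta-(2^r-1)\,2\delta\,2^{n/2}>0.$$
So $\rho(t)\in\lambda_0+W^\perp$ for some $t\in F'$. But $\rho(t)=A(x)/x$ for $x=U(t)+x_0$, contrary to our assumption.
\end{proof}

\section{Component functions of degree greater than two}\label{se_component}

We now construct shifted-bent mappings with $m$ close to $n$. In this section $F=\F_{2^m}$, with absolute trace $\Tr$, and $Z$ is an $\F_2$-space of dimension $n-m$.

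\begin{lemma}\label{le:gamma}
Let $\gamma:F\times Z\to F$. Suppose that
$$\varphi(x,z)=\Tr\bigl(\lambda(x+a)\gamma(x+a,z+b)+\lambda x\gamma(x,z)+\lambda^2ax\bigr)$$
is balanced for all $\lambda\in F^*$ and all nonzero $(a,b)\in F\times Z$. If the mapping $(x,z)\mapsto x\gamma(x,z)$ has degree $k\ge3$ over $\F_2$, then there is a shifted-bent mapping $\F_2^n\to\F_2^m$ of degree $k$.
\end{lemma}
\begin{proof}
Take a basis $\lambda_0,\dots,\lambda_{m-1}$ of $F$. Use $x_j=\Tr(\lambda_jx)$ as the first $m$ coordinates, followed by any coordinates on $Z$. The bilinear form $\Tr(\lambda_j^2ax)+a_jx_j$ is alternating, so it equals $Q_j(x+a)+Q_j(x)+Q_j(a)$ for a quadratic form $Q_j$ on $F$. Put $h_j(x,z)=\Tr(\lambda_jx\gamma(x,z))+Q_j(x)$. Then $\deg h=k$. For $\lambda=\sum_{j\in\Omega}\lambda_j$, the function \eqref{eq:sb} differs from $\varphi$ by a constant.
\end{proof}

The first construction applies a nonlinear substitution to a quadratic mapping. Budaghyan, Carlet and Pott \cite{BCP} used a related idea for almost bent functions.

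\begin{proposition}\label{pr_subfield}
Let $m=de$ with $d\ge2$ and $e\ge3$ odd. For $n=m+d-1$ and for $n=m+d$, there is a shifted-bent mapping $\F_2^n\to\F_2^m$ of degree $d+1$.
\end{proposition}
\begin{proof}
Let $K=\F_{2^d}$, with traces $\tau:F\to K$ and $\tr:K\to\F_2$. Since $e$ is odd, $\tau$ is the identity on $K$. Choose $u\in K$ with $\tr(u)=1$ if $n=m+d-1$, and let $u=0$ if $n=m+d$. Put $Z=\{z\in K:\tr(uz)=0\}$. For any $g:K\to Z$, let
$$\gamma(x,z)=z+g(\tau(x)).$$
Fix $\lambda\ne0$ and $(a,b)\ne(0,0)$, and put $s=\tau(\lambda a)$. Then
\begin{align*}
\varphi(x,z)={}&\tr\bigl(s\,(z+b+g(\tau(x+a)))\bigr)\\
&+\tr\bigl(\tau(\lambda x)\,(b+g(\tau(x+a))+g(\tau(x)))\bigr)+\Tr(\lambda^2ax).
\end{align*}
A Boolean function is balanced if some translation adds $1$ to it. If $s\notin\{0,u\}$, translate $z$ by an element $z_0\in Z$ with $\tr(sz_0)=1$. If $s\in\{0,u\}$, the first term of $\varphi$ vanishes, and three cases remain.

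Suppose that $s=u\ne0$. Translating $x$ by $a$ leaves the second term unchanged and adds $\Tr(\lambda^2a^2)=\tr(s)=1$ to the third.

Suppose that $s=0$ and $\tau(a)=0$. Then $\varphi=\Tr(\lambda x(b+\lambda a))$. This is balanced, because $b=\lambda a$ would give $b=\tau(b)=s=0$ and $a=0$.

Suppose that $s=0$ and $\tau(a)\ne0$. If $\lambda^2a=\alpha+\beta\lambda$ with $\alpha,\beta\in K$, then
$$\tau(a)=\alpha\tau(\lambda^{-1})^2+\beta\tau(\lambda^{-1})=\tau(\lambda^{-1})s=0.$$
So $\lambda^2a\notin K+K\lambda$, and there is an $x_0$ with $\tau(x_0)=\tau(\lambda x_0)=0$ and $\Tr(\lambda^2ax_0)=1$. Translating $x$ by $x_0$ adds $1$ to $\varphi$.

Finally, choose $g(0)=c\in Z\setminus\{0\}$ and $g=0$ elsewhere. For a basis $\kappa_1,\dots,\kappa_d$ of $K$,
$$\Tr(\lambda x\gamma(x,z))=\Tr(\lambda xz)+\Tr(\lambda cx)\prod_{j=1}^d\bigl(1+\Tr(\kappa_jx)\bigr).$$
This has degree at most $d+1$, with equality for $\lambda\notin K$. Now apply Lemma \ref{le:gamma}.
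\end{proof}

The second construction needs no subfield.

\begin{proposition}\label{pr_three}
For each $m\ge3$ there is a shifted-bent mapping $\F_2^{m+3}\to\F_2^m$ of degree $3$.
\end{proposition}
\begin{proof}
Choose $c_3\in F\setminus\F_2$ of trace $0$, then $c_2$ of trace $0$ with $\Tr(c_2c_3)=1$, and $c_1$ of trace $1$. The trace form is nondegenerate on the $2$-dimensional space $H=\langle c_2,c_3\rangle$. Let $Z=\F_2^3$, and let $\gamma$ depend only on $z$:
$$\gamma(z)=z_1c_1+z_2c_2+(z_3+z_1z_2)c_3.$$
Then $x\gamma(z)$ has degree $3$. Fix $\lambda\ne0$ and $(a,b)\ne(0,0)$. Put $w=\lambda a$ and $S=\{z:\gamma(z+b)+\gamma(z)=w\}$. Summing first over $x$ gives
$$\sum_{x,z}(-1)^{\varphi(x,z)}=2^m\sum_{z\in S}(-1)^{\Tr(w\gamma(z+b))}.$$
By Lemma \ref{le:gamma}, it suffices to show that this vanishes. We may assume that $S$ is nonempty, which forces $b\ne0$.

If $b_1=1$, then $\Tr(w)=1$. The translation $z\mapsto z+b$ preserves $S$ and changes the exponent by $\Tr(w^2)=1$, so the sum vanishes.

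If $b_1=0$, then $\gamma(z+b)+\gamma(z)=b_2c_2+(b_3+z_1b_2)c_3$. So $w$ is a nonzero element of $H$, and $S$ is a union of planes on which $z_1$ is constant. On each such plane $\gamma(z+b)$ runs through a coset of $H$, so the sum vanishes again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_component}]
The degree bound is Theorem \ref{th_degree}, and Proposition \ref{pr_subfield} with $n=m+d-1$ attains it. The case $m=n$ of the bound gives $m(n)\le n-1$, and Proposition \ref{pr_three} gives $m(n)\ge n-3$ for $n\ge6$. If $n\ge7$ and $n\equiv3\pmod4$, apply Proposition \ref{pr_subfield} with $d=2$ and $e=(n-1)/2$.
\end{proof}

Proposition \ref{pr_subfield} also gives $m(n)\ge n-2$ for all $n\ge8$ with $n\equiv0\pmod4$ or $n\equiv5\pmod6$. We have not been able to settle the remaining part of Zhou's second problem.

\begin{problem}
For $n\ge6$ with $n\not\equiv3\pmod4$, decide which of $n-1$, $n-2$ and $n-3$ equals $m(n)$.
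\end{problem}

\end{document}
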